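\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\aut}{\mathfrak{a}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\pf}{\noindent\textbf{Proof.\ \ }}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{\textbf{Diagonal extensions and a global Lie-Cartan Theorem on closed manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
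We prove a global form of Cartan's classification of primitive infinite
transformation groups. If a family of smooth vector fields on a closed manifold
has controllable two-point motion, then either it generates a finite
dimensional Lie algebra, or the $C^\infty$ closure of the group generated by
its flows contains one of the four classical groups: the diffeomorphisms
isotopic to the identity, or the exact volume preserving, Hamiltonian, or
contact ones. Here volume and symplectic forms are defined locally, up to
constant factors. As consequences, in dimension at least two the
controllability of four points implies that of any number of points, and on
every closed connected manifold an open and dense set of pairs of vector fields
generates a dense subgroup of $\Diff_0(M)$. Examples show that the statements
are sharp.
\end{abstract}

\section{Introduction}

A family of vector fields has {\bfi controllable $m$-point motion} when its
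flows can steer $m$ distinct points simultaneously and independently (a precise
definition is given in the next section). Controllability of two points forces
the Lie algebra of the family to be primitive, and the infinite dimensional
primitive algebras were listed by Cartan~\cite{Cartan}; see \cite{GQS,MT,Shnider}
for modern proofs. That list is formal. It tells us which Taylor series occur,
but not which vector fields or diffeomorphisms can be approximated on the whole
manifold. The global problem is to determine the closure of the group that the
flows generate. In control theory it takes the following form: do rank
conditions at finitely many points imply approximate controllability on the
group of diffeomorphisms, and is that property generic?

The results known to us fall into three classes. Agrachev and
Caponigro~\cite{AC} obtain all of $\Diff_0(M)$ when the fields may be
multiplied by arbitrary functions. For finitely many fields, the
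controllability of finite sets of points is generic~\cite{AS,CLT}. To pass to
diffeomorphisms, however, Agrachev and Sarychev~\cite{AS,AS2} \emph{assume}
that the Lie algebra approximates all vector fields, and on $\R^n$
interpolation does not in general imply approximation~\cite{CLLS}. Finally,
density has been verified for particular generators on manifolds with a large
symmetry group. This goes back to Lukatskii~\cite{Luk}. Recently
DeTurck~\cite{DeTurck} treated spheres, and Jiang and Chen~\cite{JC} proved that
the algebraic vector fields on a compact homogeneous space are generated by two
elements. The analogous classification problem for closed groups of
homeomorphisms is studied in \cite{GM,KT,LeRoux}.

In this paper we solve the global problem for smooth vector fields on an
arbitrary closed manifold. Theorem~\ref{main} says that, outside the finite
dimensional case, there is no obstruction beyond the geometric structures in
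Cartan's list and finite coverings. No analyticity, symmetry, or module
structure is assumed. We deduce a necessary and sufficient condition for
density in $\Diff_0(M)$ that involves only pairs of points and one $3$-jet
(Corollary~\ref{criterion}), and we show that it holds for an open and dense
set of pairs of vector fields (Theorem~\ref{generic}).

Our setting draws on the proof by L\'azaro-Cam\'{\i} and Ortega~\cite{LO} of
the stochastic Lie-Scheffers Theorem. Following Lie, they extend the vector
fields diagonally to several copies of the manifold, pass to the
Stefan-Sussmann extension, and use a rank condition there to turn linear
combinations with variable coefficients into combinations with constant
coefficients. We apply both extensions to systems that have no superposition rule.
In a step that loosely resembles their last one, a rank condition on two copies allows us to make the coefficients constant on
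each small cell of frequencies (Lemma~\ref{almost}). If the algebra missed a
classical vector field, this would give an elliptic estimate on the algebra,
and hence finite dimensionality. Two further tools are borrowed. The averaging
operators are of the kind used in the microlocal study of Lie group
representations~\cite{Howe,NV}, and the identities (\ref{diffW}) and
(\ref{diffS}) are in the spirit of the differentiators of Billig and
Futorny~\cite{BF}.

Section~\ref{sec2} introduces the Lie algebra attached to a family of vector
fields and translates controllability into a rank condition.
Section~\ref{sec3} states and proves the main theorem. Section~\ref{sec4} draws
the consequences for groups generated by flows, and Section~\ref{sec5} deals
with generic systems and their stochastic flows. The last section collects
examples.

\section{Diagonal extensions and invariant Lie algebras}
\label{sec2}

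Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge1$,
with an auxiliary Riemannian metric. The spaces $\X(M)$ and $\Diff(M)$ carry
the $C^\infty$ topology. We write $\|\cdot\|_m$ for the $C^m$ norm, $\exp X$
for the time one map of $X$, and $L_X$ for the Lie derivative. For a subspace
$\g\subset\X(M)$, we denote by $\g(x)$ its space of values at $x$, by
$J^k_x(\g)$ its space of $k$-jets at $x$, and by $\g_x$ the set of its elements
that vanish at $x$. The {\bfi linear isotropy} at $x$ is
$\{DX(x)\mid X\in\g_x\}$.

\begin{definition}
Let $M^{(m)}$ be the manifold of $m$-tuples of distinct points of $M$. The
{\bfi diagonal extension} of $X\in\X(M)$ is the vector field
$(x_1,\ldots,x_m)\mapsto(X(x_1),\ldots,X(x_m))$ on $M^{(m)}$. A Lie subalgebra
$\g\subset\X(M)$
\begin{itemize}
\item satisfies the {\bfi $m$-point rank condition} if the diagonal extensions
of its elements span every tangent space of $M^{(m)}$;
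\item is {\bfi primitive} if, for every $x$, $\g(x)=T_xM$ and $\g_x$ is a
maximal subalgebra of $\g$;
\item is {\bfi invariant} if it is closed and $(\exp X)^*\g=\g$ for all
$X\in\g$.
\end{itemize}
\end{definition}

Let $\D\subset\X(M)$, let $G_\D$ be the group generated by the flows of its
elements, and let $\overline{G}_\D$ be the closure of that group. The $m$-point
motion of $\D$ is {\bfi controllable} if $G_\D$ is transitive on each connected
component of $M^{(m)}$; for $n\geq2$ there is only one component. The
Stefan-Sussmann extension of $\D$ is
$\D'=\{\varphi_*Y\mid\varphi\in G_\D,\ Y\in\D\}$. We write $\g_\D$ for its
closed linear span.

\begin{proposition}
\label{dictionary}
\begin{enumerate}
\item[{\bf (i)}] $\g_\D$ is an invariant Lie algebra, and $\overline G_\D$
contains the time one map of every smooth time-dependent vector field with
values in $\g_\D$.
\item[{\bf (ii)}] The $m$-point motion of $\D$ is controllable if and only if
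$\g_\D$ satisfies the $m$-point rank condition.
\item[{\bf (iii)}] If $M$ and $\D$ are real analytic, then $\g_\D$ is the
closure of the Lie algebra $\Lie(\D)$ generated by $\D$.
\item[{\bf (iv)}] An invariant algebra $\g$ that satisfies the two-point rank
condition is primitive.
\end{enumerate}
\end{proposition}

\pf {\bf (i)} By Trotter's product formula and the continuous dependence of
flows on vector fields, the fields whose flows lie in $\overline G_\D$ form a
closed vector space. It contains $\D'$, and hence $\g_\D$. Since
$\overline G_\D$ preserves $\g_\D$, so do the flows of the elements of $\g_\D$.
Differentiating, we see that $\g_\D$ is a Lie algebra. Time-dependent fields
are approximated by piecewise constant ones.

{\bf (ii)} By the orbit theorem~\cite{Stefan,Sussmann}, the orbits of $G_\D$ in
$M^{(m)}$ are connected immersed submanifolds whose tangent spaces are spanned
by the diagonal extensions of $\D'$. The rank condition therefore says that all
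orbits are open.

{\bf (iii)} Let $u$ be a continuous linear functional that annihilates
$\Lie(\D)$. For $Y\in\D$ and $Z\in\Lie(\D)$, the function
$t\mapsto u((\exp tY)^*Z)$ is analytic and has zero Taylor series at $0$. So
the closure of $\Lie(\D)$ is $G_\D$-invariant and contains $\D'$.

{\bf (iv)} Let $\mathfrak h$ be a subalgebra with
$\g_x\subsetneq\mathfrak h\subset\g$. It is closed and has finite codimension.
Take $Y\in\mathfrak h$ with $Y(x)\neq0$. For $X\in\mathfrak h$, the class of
$(\exp tY)^*X$ in $\g/\mathfrak h$ solves the linear differential equation
induced by $L_Y$, with initial value zero. Hence the flow of $Y$ preserves
$\mathfrak h$. At $y=\exp(tY)(x)\ne x$ we have
$\mathfrak h(y)\supset\g_x(y)=T_yM$. It follows that $\mathfrak h(x)=T_xM$,
that is, $\mathfrak h=\g$. \quad$\blacksquare$

\medskip

We now describe the models. Each has adapted charts, a Lie algebra $\aut$ of
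infinitesimal automorphisms, a vector bundle $E$ of potentials, and a
differential operator $P:\Gamma(E)\to\aut$ of order at most one.

\begin{definition}
A {\bfi classical structure} on $M$ is one of the following.
\begin{enumerate}
\item[{\bf (W)}] The smooth structure alone. Here $\aut=\X(M)$, $E=TM$, and $P$
is the identity.
\item[{\bf (S)}] For $n\ge3$, an atlas whose transition maps have locally
constant Jacobian determinant. Here $\aut$ consists of the fields of constant
divergence, $E=\Lambda^2TM$, and $(P\pi)^j=\sum_i\partial_i\pi^{ij}$.
\item[{\bf (H)}] For $n=2l$, an atlas whose transition maps multiply
$\omega_0=dx_1\wedge dx_2+\cdots+dx_{n-1}\wedge dx_n$ by locally constant
factors. Here $\aut$ consists of the fields with $L_X\omega_0=c\,\omega_0$ for a
constant $c$. The line bundle $E\subset\Lambda^2TM$ is spanned by the Poisson
bivector $\Pi$, and $P(f\Pi)=X_f$ is the Hamiltonian field of $f$.
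\item[{\bf (K)}] For $n=2l+1\ge3$, a contact hyperplane field $\mathcal C$,
equal in adapted charts to the kernel of $\alpha=dz-p\cdot dq$. Here $\aut$
consists of the contact fields, $E=TM/\mathcal C$ is locally trivialized by
$\alpha$, and
\[
Pf=X_f=-f_p\cdot\partial_q+(f_q+pf_z)\cdot\partial_p+(f-p\cdot f_p)\partial_z .
\]
\end{enumerate}
The {\bfi classical algebra} is $\s=P(\Gamma(E))$. The {\bfi classical group}
$\mathcal S$ consists of the time one maps of the smooth time-dependent fields
with values in $\s$.
\end{definition}

\begin{remark}
\normalfont We will use the following standard facts. The operator $P$ commutes
with the automorphisms of the structure. The algebra $\s$ is a closed ideal of
finite codimension in $\aut$. Indeed, $\s=\aut$ in cases (W) and (K), and
otherwise the codimension is at most one plus the dimension of a de Rham
cohomology group with coefficients in a flat line bundle. Since potentials can
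be cut off, every tangent vector is the value of an element of $\s$ with
arbitrarily small support. The linear isotropy of $\s$ is $\mathfrak{gl}_n$,
$\mathfrak{sl}_n$, and $\mathfrak{sp}_{2l}$ in the first three cases. In case
(K) its only proper nonzero invariant subspace is $\mathcal C_x$.

In case (W), $\mathcal S=\Diff_0(M)$, and in case (K) it is the identity
component of the contact group. When an atlas of type (S) or (H) comes from a
global volume or symplectic form, $\mathcal S$ is the exact volume preserving
group or the Hamiltonian group.
\end{remark}

\section{The global Lie-Cartan Theorem}
\label{sec3}

We first recall the formal classification, which in the real case is proved in
\cite{MT,Shnider}; the passage from abstract algebras to formal coordinates is
the realization theorem of \cite{GS}. Let $L$ be an infinite dimensional Lie
algebra of formal vector fields at $0\in\R^n$, closed in the topology of formal
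power series. Suppose that $L(0)=\R^n$ and that the fields vanishing at $0$
form a maximal subalgebra. Then, after a formal change of coordinates, one of
the following holds:
\begin{itemize}
\item $L$ consists of all formal vector fields;
\item $n\ge3$ and $L$ consists of all those with zero divergence, or of all
those with constant divergence;
\item $L$ consists of all those with $L_X\omega_0=0$, or of all those with
$L_X\omega_0\in\R\omega_0$;
\item $n\geq 3$ and $L$ consists of all formal contact fields;
\item $\R^n=\mathbb C^{n/2}$ and every element of $L$ is holomorphic.
\end{itemize}

\begin{theorem}[Global Lie-Cartan Theorem]
\label{main}
Let $\g\subset\X(M)$ be an infinite dimensional invariant Lie algebra on a
closed connected manifold.
\begin{enumerate}
\item[{\bf (i)}] If $\g$ satisfies the two-point rank condition, then $M$ has a
classical structure such that $\s\subset\g\subset\aut$.
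\item[{\bf (ii)}] If $\g$ is primitive, then there is a finite covering
$M\to M'$ such that $\g$ is the lift of an algebra on $M'$ as in {\bf (i)}.
\end{enumerate}
\end{theorem}

\pf In both parts $\g$ is primitive, by Proposition~\ref{dictionary}. Let $G$
be the group generated by $\exp\g$. It preserves $\g$ and is transitive on $M$.
Therefore the spaces $J^k_x(\g)$ form a smooth vector bundle $J^k(\g)$, and by
compactness finitely many elements of $\g$ span all its fibers. We begin with
two lemmas that are used in both parts.

\begin{lemma}
\label{structure}
There is a classical structure such that $\g\subset\aut$ and
$J^k_x(\s)\subset J^k_x(\g)$ for all $k$ and $x$. It is the only structure of
its type that $\g$ preserves.
\end{lemma}

\pf Fix $x$, and let $L$ be the formal closure of the algebra of Taylor series
of $\g$ at $x$. Its isotropy subalgebra is maximal, because an intermediate
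subalgebra would pull back to one between $\g_x$ and $\g$.

The algebra $\g$ lies in the kernel of the differential operator
$X\mapsto j^kX \bmod J^k(\g)$. The symbol of this operator is injective unless
some $\xi^k\otimes v\ne0$ is the leading term of an element of $L$. If $L$ is
finite dimensional, there is no such term for large $k$. If $L$ is holomorphic,
there is none for $k=1$, since complex linear maps have even real rank. An
operator with injective symbol on a closed manifold has finite dimensional
kernel. Both cases are therefore excluded, and $L$ is of one of the first four
kinds in the list. For the first kind there is nothing more to prove.

For the others we use the following observation. Suppose that an $L$-invariant
formal section of a natural bundle has, as its value at $x$, the only point of
the fiber fixed by $\g_x$. The stabilizer of $x$ in $G$ normalizes $\g_x$, so
it fixes that point. The point thus extends to a $G$-invariant section, which
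is the only one. This section is smooth, because
$t\mapsto\exp(\sum t_iX_i)(x)$ is a chart when $X_1,\ldots,X_n\in\g$ are
independent at $x$. Its Taylor series is the given formal section, because
invariance under $X_1,\ldots,X_n$ determines all derivatives from the value at
$x$.

In the contact case we apply this to the bundle of hyperplanes. We obtain an
invariant hyperplane field that is contact at $x$, and hence everywhere. In the
volume and symplectic cases we apply it to the bundle of connections on the
line bundle of densities, with the formal connection for which Lebesgue measure
is parallel. Two fixed points would differ by a covector fixed by the linear
isotropy, so there is only one. The resulting connection is flat at $x$, and
hence everywhere. In the volume case its local parallel densities define a
structure of type (S). In the symplectic case we also extend the invariant line
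$\R\omega_0\subset\Lambda^2T_x^*M$. The local sections $\omega$ of this line
bundle for which $|\omega^{l}|$ is parallel and nonzero are unique up to
constant factors. They satisfy $d\omega=0$ at $x$, and hence everywhere, and
Darboux's theorem gives a structure of type (H).

In each case $G$ preserves the structure, and the Taylor series of the
structure at $x$ is the formal model. So $L$ contains the Taylor series of
$\s$, and transitivity gives the same conclusion at every point.
\quad$\blacktriangledown$

\medskip

Given $X_1,\ldots,X_N\in\g$ and $t\in\R^N$, we write $X_t=\sum_it_iX_i$ and
$\varphi_t=\exp X_t$.

\begin{lemma}
\label{near}
There exist $X_1,\ldots,X_N\in\g$, spanning every tangent space, and $c,r_0>0$
with the following property. If $0<\dist(x,y)\le r_0$ and $\eta\in T_y^*M$,
then some unit vector $t\in\R^N$ satisfies
\begin{equation}
\label{sep0}
X_t(x)=0,\qquad \langle\eta,X_t(y)\rangle\ge c\,\dist(x,y)^3|\eta| .
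\end{equation}
\end{lemma}

\pf Choose the $X_i$ so that their $3$-jets span every fiber of $J^3(\g)$. We
work in one of finitely many adapted charts and put $r=|y-x|$. Let $w\in T_yM$
be a unit vector with $\langle\eta,w\rangle=|\eta|$. There is a $1$-jet of
potential at $y$, of bounded size, that $P$ maps to $w$. Let
$\zeta(z)=\langle z-x,y-x\rangle/r^2$, and choose an affine map $\ell$ such
that $a=\zeta^2\ell$ has that $1$-jet at $y$. The coefficients of $\ell$ are
$O(r^{-1})$, so those of the polynomial $a$ are $O(r^{-3})$. Moreover
$Pa(x)=0$ and $Pa(y)=w$.

By Lemma~\ref{structure} there is $t$ with $|t|\le Cr^{-3}$ and
$j^3_xX_t=j^3_x(Pa)$. Taylor's formula gives $|X_t(y)-w|\le Cr^{-3}r^4$. It
remains to take $r_0$ small and to normalize $t$. \quad$\blacktriangledown$

\medskip

\noindent{\bf Proof of (i).} By the rank condition and the compactness of
$\{\dist(x,y)\ge r_0\}$, we may enlarge the family $X_1,\ldots,X_N$ and
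decrease $c$ so that (\ref{sep0}) can be achieved for all $x\ne y$. This family
is fixed from now on. For $\tau\in\R^N$, let $\delta_x(\tau)$ be the length of
the orthogonal projection of $\tau$ on $N_x=\{t\mid X_t(x)=0\}$. Then, for some
$c'>0$,
\begin{equation}
\label{sep}
\delta_x(\tau)+\delta_y(\tau)\ge c'\dist(x,y)^3|\tau| .
\end{equation}
To see this, write $\tau=\tau'+\tau''$ with $\tau'\in N_y$ and
$\tau''\perp N_y$. We have $\tau''=(\langle\eta,X_i(y)\rangle)_i$ for some
$\eta$, and $|\tau''|\le C|\eta|$. Pairing $\tau$ with the vector $t$ of
(\ref{sep0}) gives $\delta_x(\tau)\ge c\dist(x,y)^3|\eta|-|\tau'|$. Since
$|\tau'|=\delta_y(\tau)$, the inequality (\ref{sep}) follows.

Let $B\subset\R^N$ be a small closed ball about $0$ on which
$t\mapsto\varphi_t(x)$ is a submersion for every $x$. For a smooth function $b$
supported in the interior of $B$, put
\[
T_bX=\int b(t)\,\varphi_t^*X\,dt .
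\]
Since $\g$ is invariant, $T_b$ preserves $\g$, or its complexification if $b$
is complex. Integration along the fibers of the submersion
$(x,t)\mapsto(x,\varphi_t(x))$ shows that $T_b$ has a smooth kernel and that
\begin{equation}
\label{smoothing}
\|T_bX\|_m\le C_m\|b\|_{C^m}\|X\|_0 .
\end{equation}

Let $\mathcal U$ be the unital algebra of differential operators generated by
the $L_Z$ with $Z\in\s$. We do not know yet that $\mathcal U$ preserves $\g$.
The next lemma says that it does so up to an error that is as regular as we
wish.

\begin{lemma}
\label{almost}
For every $D\in\mathcal U$ and every $m$ there is a constant $C$ such that
\[
\inf_{Y\in\g}\|DX-Y\|_m\le C\|X\|_0\qquad\text{for all }X\in\g .
\]
\end{lemma}

\pf \emph{Decomposition.} Take $\psi_0\in C_c^\infty(\R^N)$ equal to $1$ for
$|\tau|\le1$ and to $0$ for $|\tau|\geq2$, and let
$\psi(\tau)=\psi_0(\tau)-\psi_0(2\tau)$. Take $\chi\in C_c^\infty(\R^N)$ with
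$\sum_{a\in\mathbb Z^N}\chi(\tau-a)=1$, and take $\beta$ supported in the
interior of $B$ and equal to $1$ near $0$. Fix a large $\lambda_0$. For
$\nu=(\lambda,a)$, with $\lambda=2^j\lambda_0$, $j\ge1$, and $a\in\mathbb Z^N$,
put
\[
F_\nu(\tau)=\psi(\tau/\lambda)\,\chi(\lambda^{-1/2}\tau-a),\qquad
\tau_\nu=\lambda^{1/2}a .
\]
We keep only the indices with $F_\nu\ne0$. There are $O(\lambda^{N/2})$ of them
for each $\lambda$, and they satisfy $\lambda/4\le|\tau_\nu|\le4\lambda$. With
the notation $\check F(t)=(2\pi)^{-N}\int F(\tau)e^{-i\tau\cdot t}d\tau$, we
have
\[
\check F_\nu(t)=\lambda^{N/2}e^{-i\tau_\nu\cdot t}\,b_\nu(\lambda^{1/2}t),
\]
where the $b_\nu$ form a bounded set of Schwartz functions. Let
$T_\nu=T_{\beta\check F_\nu}$, and define $T_0$ in the same way from
$\psi_0(\tau/\lambda_0)$. The sum of this last function and of the $F_\nu$ with
$\lambda\le\Lambda=2^J\lambda_0$ is $\psi_0(\tau/\Lambda)$, whose transform is
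an approximate identity. Hence, using also (\ref{smoothing}),
\begin{equation}
\label{resolution}
T_0X+\sum_{\lambda\le\Lambda}T_\nu X\longrightarrow X\ \text{ in }C^\infty,
\qquad \|T_\nu X\|_j\le C_j\lambda^{N+j}\|X\|_0 .
\end{equation}

\emph{Localization.} Let $K_\nu=\{x\mid\delta_x(\tau_\nu)\le\lambda^{3/4}\}$.
By (\ref{sep}), its diameter is $O(\lambda^{-1/12})$. We claim that, for every
$R$,
\begin{equation}
\label{negligible}
|T_\nu X(x)|\le C_R\lambda^{-R}\|X\|_0\qquad\text{if }x\notin K_\nu .
\end{equation}
Since $b_\nu$ decreases rapidly, inserting the factor $\beta(\lambda^{1/3}t)$
in the integral produces an error of this size. In a chart around $x$, the
remaining integral has the form
\[
\int e^{-i\tau_\nu\cdot t}A(t)\,X(\varphi_t(x))\,dt,\qquad
|\partial^\gamma A|\le C_\gamma\lambda^{N/2+|\gamma|/2},
\]
where the matrix $A$ is supported in $|t|\le C\lambda^{-1/3}$. Choose a unit
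vector $w\in N_x$ with $\tau_\nu\cdot w>\lambda^{3/4}$. Let $W(t)$ be the
orthogonal projection of $w$ on the kernel of the differential at $t$ of
$t\mapsto\varphi_t(x)$. This is a vector field on $B$ with uniformly bounded
derivatives and with $W(0)=w$. By construction it annihilates the function
$t\mapsto X(\varphi_t(x))$. On the support of $A$, the function
$h=\tau_\nu\cdot W$ satisfies
\[
h\ge\lambda^{3/4}-C\lambda^{2/3}\ge\tfrac12\lambda^{3/4},\qquad
|\partial^\gamma(1/h)|\le C_\gamma\lambda^{-3/4+|\gamma|/4}.
\]
We integrate by parts using
$e^{-i\tau_\nu\cdot t}=(i/h)\,W(e^{-i\tau_\nu\cdot t})$. No derivative falls on
$X$, and each step improves the bounds on the amplitude by a factor
$\lambda^{-1/4}$. This proves (\ref{negligible}).

Choose a ball $B_\nu$, with center $x_\nu$ and radius $C\lambda^{-1/12}$, that
contains the $\lambda^{-1/12}$-neighborhood of $K_\nu$. Outside $B_\nu$, the
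bound (\ref{negligible}) also holds for each derivative of $T_\nu X$. This
follows from (\ref{resolution}) and the elementary inequality
\[
|\partial^\gamma f(x)|\le C\Big(\rho^{-j}\sup_{B(x,\rho)}|f|+\rho\|f\|_{j+1}\Big),
\qquad|\gamma|\le j,
\]
where $\rho$ is taken to be a large negative power of $\lambda$.

\emph{Freezing the coefficients.} Write $D$ as a noncommutative polynomial of
degree $e$ in $L_{Z_1},\ldots,L_{Z_p}$, with $Z_i\in\s$. Let $k$ be a large
integer. By Lemma~\ref{structure} there are $Y_{i,\nu}\in\g$ with the same
$k$-jet as $Z_i$ at $x_\nu$, and they can be taken in a bounded subset of a
finite dimensional subspace of $\g$. Let $D_\nu$ be the same polynomial in the
$L_{Y_{i,\nu}}$. It preserves $\g$. The coefficients of $D-D_\nu$ are bounded
in $C^\infty$, uniformly in $\nu$, and vanish to order at least $k-e$ at
$x_\nu$.

On $B_\nu$, the derivatives of order at most $m$ of $(D-D_\nu)T_\nu X$ are
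therefore bounded by
\[
C\lambda^{-(k-e-m)/12}\lambda^{N+m+e}\|X\|_0 .
\]
Outside $B_\nu$ they are $O(\lambda^{-R})\|X\|_0$ for every $R$. We fix $k$ so
large that $\|(D-D_\nu)T_\nu X\|_m\le C\lambda^{-N}\|X\|_0$. These bounds are
summable over $\nu$, and $\|DT_0X\|_m\le C\|X\|_0$. By (\ref{resolution}),
\[
\limsup_{\Lambda\to\infty}\Big\|DX-\sum_{\lambda\le\Lambda}D_\nu T_\nu X\Big\|_m
\le C\|X\|_0 .
\]
The real parts of these finite sums belong to $\g$. \quad$\blacktriangledown$

\medskip

Suppose now, for a contradiction, that $\s\not\subset\g$. By the Hahn-Banach
Theorem, some continuous functional $u_0$ annihilates $\g$ but not $\s$. If $b$
is a real function close enough to the Dirac mass, the same is true of
$u_0\circ T_b$, which is given by integration against a smooth density-valued
one-form. Let $\mathcal N$ be the space of all such smooth functionals that
annihilate $\g$. It is $G$-invariant and does not annihilate $\s$.

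Let $u\in\mathcal N$, $D,D'\in\mathcal U$, and $X\in\g$. By Lemma~\ref{almost}
we can write $DX=Y+R$ and $D'X=Y'+R'$, where $Y,Y'\in\g$ and
$\|R\|_m+\|R'\|_m\le C\|X\|_0$, with $m$ larger than the orders of $D$ and
$D'$. Since $u([Y,Y'])=0$,
\[
u([DX,D'X])=u([DX,R'])+u([R,D'X])-u([R,R']).
\]
As $u$ is smooth, we can integrate by parts to remove all the derivatives from
$X$. This gives
\begin{equation}
\label{quadratic}
|u([DX,D'X])|\le C\|X\|_0^2\qquad\text{for all }X\in\g,
\end{equation}
where $C$ depends only on $u$, $D$, and $D'$.

In cases (W) and (S) we work with vector fields. We put $\mathfrak e=\g$,
$\mathfrak e_0=\s$, and $B_u(X,X')=u([X,X'])$. In cases (H) and (K) we work
with potentials, on which the $L_Z$ also act. We put $\mathfrak e=P^{-1}(\g)$,
$\mathfrak e_0=\Gamma(E)$, and $B_u(f,f')=u([Pf,Pf'])$. In all four cases
$\mathfrak e$ is infinite dimensional, because $\s$ has finite codimension in
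$\aut$. For $Z\in\s$, the operator $L_Z$ maps $\mathfrak e$ and $\mathfrak e_0$
into $\mathfrak e_0$ and has scalar principal symbol $\langle\xi,Z\rangle$. Let
$r=2$ in case (S) and $r=1$ otherwise.

\begin{lemma}
\label{coercive}
Every $x\in M$ has a neighborhood $U$ for which there is a finite sum
$Q(f)=\sum_iB_{u_i}(D_if,D_i'f)$, with $u_i\in\mathcal N$ and with $D_i,D_i'$
polynomials in the $L_Z$, $Z\in\s$, such that
\[
\|f\|_{H^r}^2\le C_1Q(f)+C_2\|f\|_{H^{r-1}}^2
\]
for all $f\in\mathfrak e_0$ supported in $U$.
\end{lemma}

\pf We use an adapted chart centered at $x$. The vector fields $Z$ that appear
below agree near $x$ with elements of $\s$, and we take $U$ small enough for
this agreement to hold on $U$.

\smallskip
\emph{Case} (W). The values of the elements of $\mathcal N$ form a nonzero
$G$-invariant family of subspaces. Since the linear isotropy is irreducible,
there are $u_a\in\mathcal N$ with $u_a(x)=-dx_a$. For a linear form $\zeta$ and
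a constant vector $v$, a direct computation gives
\begin{equation}
\label{diffW}
\big(L_{\zeta^2v}L_v-2L_{\zeta v}L_{\zeta v}+L_vL_{\zeta^2v}\big)X
=-4\,\zeta(v)\,\zeta(X)\,v .
\end{equation}
These endomorphisms span all constant matrices. Hence the operators
$X\mapsto X^c\partial_a$ and $X\mapsto(\partial_aX^c)\partial_a$ agree on $U$
with elements of $\mathcal U$. If $h_a$ is the coefficient of $dx_a$ in $u_a$,
then
\[
B_{u_a}\big(X^c\partial_a,(\partial_aX^c)\partial_a\big)
=-2\int h_a(\partial_aX^c)^2-\int(\partial_ah_a)X^c\,\partial_aX^c .
\]
We take $U$ so small that $h_a\le-1/2$ on it, and we sum over $a$ and $c$.

\smallskip
\emph{Case} (S). Write $u(P\pi)=\int w_u(\pi)$, where $w_u$ is a smooth
density-valued two-form. Some $w_u$ is nonzero, and $\Lambda^2(\R^n)^*$ is
irreducible under $\mathfrak{sl}_n$. By $G$-invariance, $w_u(x)$ can therefore
be prescribed arbitrarily. For divergence free fields we have
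$[X,X']=P(X\wedge X')$, so that $B_u(X,X')=\int w_u(X,X')$. For distinct
indices $a,b,c$, put
\begin{equation}
\label{diffS}
D^c_{ab}X:=\big(L_{x_c\partial_a}L_{\partial_b}-L_{\partial_a}L_{x_c\partial_b}\big)X
=(\partial_aX^c)\partial_b-(\partial_bX^c)\partial_a .
\end{equation}
Given $a\ne c$, choose a third index $b$ and choose $u$ with
$w_u(x)=dx_b\wedge dx_c$. We have
\begin{align*}
L_{\partial_a}D^c_{ab}X&=(\partial_a^2X^c)\partial_b-(\partial_a\partial_bX^c)\partial_a,\\
D^b_{ac}D^c_{ab}X&=(\partial_a^2X^c)\partial_c-(\partial_a\partial_cX^c)\partial_a .
\end{align*}
The form $dx_b\wedge dx_c$ takes the value $(\partial_a^2X^c)^2$ on this pair.
Summing over $a\neq c$ we obtain a form $Q$ with
\[
Q(X)\ge\sum_{a\ne c}\|\partial_a^2X^c\|_{L^2}^2-\varepsilon\|X\|_{H^2}^2,
\]
where $\varepsilon\to0$ as $U$ shrinks. Let $\xi\in\R^n$ and $v\in\mathbb C^n$
be nonzero, with $\xi\cdot v=0$. Then $\sum_{a\ne c}\xi_a^4|v^c|^2>0$.
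Otherwise, for an index $c$ with $v^c\ne0$, only $\xi_c$ would be nonzero, and
$\xi\cdot v=\xi_cv^c\ne0$. Since $X\in\s$ is divergence free, Plancherel's
formula gives the required estimate.

\smallskip
\emph{Cases} (H) \emph{and} (K). In the chart, write $u(Pf)=\int wf$ with $w$
smooth. For potentials supported in the chart, integration by parts gives
\[
B_u(f,f')=\int f\,(V_uf'+h_uf'),
\]
with $V_u$ a vector field and $h_u$ a function. The field $V_u$ is the
principal symbol of $B_u$, so it is intrinsic up to a factor in a line bundle.
Thus the values of the $V_u$, $u\in\mathcal N$, form a $G$-invariant
distribution. We claim that this distribution is $TM$.

In case (K), $[X_f,X_{f'}]$ has potential $ff'_z-X_{f'}f$, and
$\operatorname{div}X_{f'}=(l+1)f'_z$. Therefore
\[
B_u(f,f')=\int f\,\big(X_{f'}w+(l+2)wf'_z\big),\qquad \alpha(V_u)=(l+2)w .
\]
Some $w$ is nonzero, so the distribution is not contained in $\mathcal C$. As
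it is invariant under the linear isotropy, it equals $TM$.

In case (H), $B_u(f,f')=\int w\,X_ff'$ and $V_u=-X_w$. By irreducibility it is
enough to show that some $V_u$ is nonzero. Otherwise, take $u$ that does not
annihilate $\s$. Its coefficient $w$ is then a nonzero constant in every
connected adapted chart. Replacing $\omega_0$ by $c\,\omega_0$ divides $w$ by
$c|c|^l$, so there is exactly one normalization of the local symplectic form
for which $w=1$. These normalized forms glue to a global symplectic form, for
which $u(X_f)$ is the integral of $f$ against the Liouville measure. Taking
$f=1$ gives a contradiction. The claim is proved.

Now choose $u_a\in\mathcal N$ and $Z_a\in\s$ with
$V_{u_a}(x)=\partial_a=-Z_a(x)$. Then
\[
Q(f):=\sum_aB_{u_a}(f,L_{Z_a}f)
=-\sum_a\int(V_{u_a}f)(Z_af)+O\big(\|f\|_{H^1}\|f\|_{L^2}\big).
\]
For small $U$, the first term is at least $\frac12\|\nabla f\|_{L^2}^2$.
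\quad$\blacktriangledown$

\medskip

Choose $Z_1,\ldots,Z_p\in\s$ that span every tangent space, each supported in
one of the neighborhoods of Lemma~\ref{coercive}. Fix an integer $k>n/2+1$. For
$f\in\mathfrak e$, we apply that lemma to $L_{Z_j}^kf$ and bound
$Q(L_{Z_j}^kf)$ by (\ref{quadratic}). With the Sobolev embedding this yields
\[
\|L_{Z_j}^kf\|_{H^r}^2\le C\|f\|_1^2+C\|f\|_{H^{r+k-1}}^2
\le C'\|f\|_{H^{r+k-1}}^2 .
\]
The operator $f\mapsto(L_{Z_j}^kf)_j$ has injective symbol. The elliptic
estimate therefore gives $\|f\|_{H^{r+k}}\le C\|f\|_{H^{r+k-1}}$ for all
$f\in\mathfrak e$. By Rellich's Theorem $\mathfrak e$ is finite dimensional.
This contradiction shows that $\s\subset\g$.

\medskip

\noindent{\bf Proof of (ii).} We first show that, for any two points $x$ and
$y$, either $\g_x=\g_y$ or $\g_x(y)=T_yM$. Suppose that $\g_x\neq\g_y$. Both
have codimension $n$, so some $X\in\g_x$ has $v=X(y)\ne0$. The codimension of
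$J^k_y(\g_x)$ in $J^k_y(\g)$ is at most $n$ and is nondecreasing in $k$, so it
is eventually constant. Hence, for large $k$, every leading term of degree $k$
at $y$ of an element of $\g$ is also the leading term of some $Z\in\g_x$.

By Lemma~\ref{structure}, these leading terms include $\zeta^kw$, for a linear
form $\zeta$ and the following vectors $w$: any $w$ in case (W); any $w$ with
$\zeta(w)=0$ in case (S); the $\omega_0$-dual of $\zeta$ in case (H); and the
$d\alpha$-dual of $\zeta|_{\mathcal C_y}$ in case (K). The field $L_X^kZ$
belongs to $\g_x$ and has value $k!\,\zeta(v)^kw$ at $y$. These values span
$T_yM$ in the first three cases and $\mathcal C_y$ in the last. In that case we
add that $\alpha([Y,Y'])=d\alpha(Y,Y')$ at $y$, for contact fields $Y,Y'$ whose
values at $y$ lie in $\mathcal C_y$. So $\g_x(y)=T_yM$ in every case.

The equivalence relation $\g_x=\g_y$ is $G$-invariant. By Lemma~\ref{near},
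distinct equivalent points are more than $r_0$ apart, so the classes are
finite. Fields $X_1,\ldots,X_n\in\g$ that are independent at $x$ are
independent at every $y$ in the class of $x$. The maps
$t\mapsto\exp(\sum t_iX_i)(y)$ are then charts at these points, and for each
small $t$ their values form one class. Hence the quotient $M'$ is a closed
manifold and $M\to M'$ is a finite covering. The flows of $\g$ descend to $M'$,
so $\g$ is the lift of an invariant algebra on $M'$. That algebra satisfies the
two-point rank condition by the dichotomy proved above. \quad$\blacksquare$

\begin{remark}
\normalfont The formal classification enters only through
Lemma~\ref{structure}, which compares the jets of $\g$ and $\s$. The new content
of the theorem is the inclusion $\s\subset\g$. In particular, $\g$ contains
nonzero fields that vanish on open sets, even when it is the closure of an
algebra of analytic fields.
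\end{remark}

\section{Groups generated by flows}
\label{sec4}

Theorem~\ref{main} and Proposition~\ref{dictionary} give at once the following
alternative.

\begin{corollary}
\label{alternative}
Let $\D\subset\X(M)$ have controllable two-point motion. Then either
$\Lie(\D)$ is finite dimensional, or there is a classical structure with
$\D\subset\aut$, $\s\subset\g_\D$, and $\mathcal S\subset\overline G_\D$.
\end{corollary}

The finite dimensional case is described by a theorem of Tits (see
\cite{Kramer}). A connected Lie group that acts effectively and doubly
transitively on a closed manifold is either a group of collineations of a
projective space of dimension at least two over $\R$, $\mathbb C$,
$\mathbb H$, or $\mathbb O$, or a simple group of real rank one acting on the
boundary of its symmetric space.

\begin{corollary}
\label{four}
Let $n\ge2$. If the four-point motion of $\D$ is controllable, then so is its
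$m$-point motion for every $m$, and $\overline G_\D$ contains a classical
group.
\end{corollary}

\pf If $\Lie(\D)$ were finite dimensional, $G_\D$ would lie in a connected Lie
transformation group~\cite{Palais} acting $4$-transitively. But collineations
preserve collinear triples, and in the rank one case the stabilizer of three
points is compact, so it cannot be transitive on their complement. Hence
$\s\subset\g_\D$ for some classical structure. The algebra $\s$ satisfies the
$m$-point rank condition for every $m$. \quad$\blacksquare$

\begin{corollary}
\label{criterion}
Let $\s$ be a classical algebra of type {\rm (W)}, {\rm (S)}, or {\rm (H)}, and
let $\D\subset\s$. Then $\g_\D=\s$ if and only if
\begin{enumerate}
\item[{\bf (a)}] the two-point motion of $\D$ is controllable, and
\item[{\bf (b)}] at some point $x$, the $3$-jets of the elements of $\D'$ span
$J^3_x(\s)$.
\end{enumerate}
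In that case $G_\D$ is dense in $\mathcal S$. For $\s=\X(M)$, these conditions
are also necessary for $G_\D$ to be dense in $\Diff_0(M)$.
\end{corollary}

\pf Clearly $\g_\D=\s$ implies (a) and (b). Conversely, assume (a) and (b). The
leading terms at $x$ of the elements of $\g_\D$ span a graded Lie algebra. In
case (W) it contains $x_1^2\partial_1$ and $x_1^3\partial_1$. In the other two
cases it contains the Hamiltonian fields of $x_1^3$ and $x_1^2x_2$ in the
variables $x_1,x_2$. Either pair generates terms of unbounded degree, so
$\g_\D$ is infinite dimensional and Theorem~\ref{main} applies. The structure
that it provides has the same type as the given one, because the four types are
distinguished by their $2$-jets. The two structures then coincide by
Lemma~\ref{structure}, so $\g_\D=\s$.

Finally, suppose that $\overline G_\D=\Diff_0(M)$. Then $\g_\D$ is nonzero and
is preserved by $\Diff_0(M)$, and hence by every $L_Z$. For each $x$ it
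contains a field $X$ that equals $\partial_1$ in some chart at $x$. The fields
$[X,Z]$, with $Z$ supported in an arbitrarily small neighborhood of $x$,
realize all jets at $x$. This gives (a) and (b). \quad$\blacksquare$

\medskip

Since $\Lie(\D)\subset\g_\D$, conditions (a) and (b) hold whenever the iterated
brackets of $\D$ satisfy the corresponding rank conditions.

\section{The flow of a generic system}
\label{sec5}

We now show that two vector fields, chosen generically, are enough.

\begin{theorem}
\label{generic}
Let $\s$ be a classical algebra of type {\rm (W)}, {\rm (S)}, or {\rm (H)} on a
closed connected manifold $M$.
\begin{enumerate}
\item[{\bf (i)}] The pairs $(X,Y)$ with $\g_{\{X,Y\}}=\s$ form an open and
dense subset of $\s\times\s$. The flows of each such pair generate a dense
subgroup of $\mathcal S$.
\item[{\bf (ii)}] The pairs that generate a dense Lie subalgebra of $\X(M)$
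form a residual subset of $\X(M)\times\X(M)$.
\end{enumerate}
\end{theorem}

\pf {\bf (i)} \emph{Openness.} Let $\D=\{X,Y\}$ satisfy $\g_\D=\s$. Finitely
many elements of $\D'$ have $3$-jets that span $J_x^3(\s)$ at every $x$. They
are obtained by pushing $X$ or $Y$ forward by fixed words in the two flows, so
they depend continuously on $(X,Y)$, and the spanning property persists. The
linear isotropy of $\s$ maps any nonzero vector onto the whole tangent space.
Taylor's formula therefore gives $r_1>0$, uniform for nearby pairs, such that
the two-point rank condition holds when $0<\dist(x,y)<r_1$. On the compact set
$\{\dist(x,y)\ge r_1\}$ it is ensured, for all nearby pairs, by finitely many
further elements of $\D'$. Corollary~\ref{criterion} applies to those pairs.

\emph{Density.} We show that (a) and (b) hold for a residual set of pairs of
potentials. For (b), fix $x$ and an adapted chart centered at $x$. Let
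$Z_0,\ldots,Z_J$ be polynomial fields of degree at most three that form a basis
of $J_x^3(\s)$. Integrating their potentials in $x_1$, we find polynomial
fields $Y_j$, locally in $\s$, that have only terms of degrees $4j,\ldots,4j+3$
and satisfy $\partial_1^{4j}Y_j=Z_j$. If $X=\partial_1$ and $Y=\sum_jY_j$ near
$x$, then $L_X^{4j}Y$ has $3$-jet $Z_j$. The determinant of the $3$-jets of the
fields $L_X^{4j}Y$ is thus a nonzero polynomial in the jets of the two
potentials at $x$. So (b) holds on an open and dense set.

For (a), note first that generically $X$ and $Y$ have no common zero, since a
common zero imposes $2n>n$ conditions. For any $x\ne y$, one of the fields
$X'=X+cY$, with $c\in\{0,1,2\}$, is then nonzero at both points. Fix the jets
at $x$ and $y$ of the potential of $X'$, and consider the $4n$ vectors
\begin{equation}
\label{vectors}
\big(L_{X'}^jY(x),\,L_{X'}^jY(y)\big)\in\R^{2n},\qquad0\le j<4n .
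\end{equation}
They depend linearly on the jets of the potential of $Y$, and we claim that
this linear map is onto. Indeed, the vectors (\ref{vectors}) are related by an
invertible triangular transformation to the Taylor coefficients of $Y$ along
the integral curves of $X'$ through $x$ and $y$. Moreover, an element of $\s$
can be prescribed arbitrarily along a short arc. This is obvious in case (W).
In case (H), any covector field along an arc is the differential of a function.
In case (S), we take an adapted chart in which the arc is the $x_1$-axis and
extend $v(x_1)$ to the divergence free field
$v(x_1)-x_2\,(v^1)'(x_1)\,\partial_2$.

The failure of $4n$ vectors to span $\R^{2n}$ has codimension $2n+1$. Hence, in
adapted charts, the jets for which some such $X'$ is nonzero at both points and
the vectors (\ref{vectors}) fail to span form a semialgebraic set of
codimension greater than $\dim M^{(2)}=2n$. By the multijet transversality
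theorem~\cite{GG}, a residual set of pairs of potentials avoids it. This
proves (a).

{\bf (ii)} For each nonempty open set in a countable basis of $\X(M)$, the
pairs whose Lie algebra meets it form an open set. So the set in question is a
$G_\delta$. Give $M$ a compatible real analytic structure. Analytic vector
fields are dense, by the Morrey-Grauert embedding theorem. By
Proposition~\ref{dictionary}~(iii), every analytic pair in the open and dense
set of part (i) generates a dense Lie algebra. \quad$\blacksquare$

\medskip

\noindent{\bf Stochastic flows.} Let $\D=\{Y_1,\ldots,Y_r\}$ and consider the
Stratonovich equation
\begin{equation}
\label{sde}
\delta\Gamma_t=\sum_{i=1}^rY_i(\Gamma_t)\,\delta B_t^i,
\end{equation}
driven by independent Brownian motions. By the support theorem for stochastic
flows \cite[Section 5.7]{Kunita}, the support in $\Diff(M)$ of the law of its
flow at a time $t>0$ is the closure of the set of time $t$ maps of the control
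system $\dot x=\sum_iu_i(t)Y_i(x)$. This closure is $\overline G_\D$. We obtain
the following complement to the results of~\cite{LO}.

\begin{corollary}
If the two-point motion of $\D$ is controllable, then either (\ref{sde}) is a
Lie-Scheffers system, in the sense that $\Lie(\D)$ is finite dimensional, or
the support of its flow contains a classical group at every positive time. For
an open and dense set of pairs $(Y_1,Y_2)$, that support is $\Diff_0(M)$.
\end{corollary}

\section{Examples}

\subsection{The conformal group.}
The conformal vector fields on $S^n$, $n\ge2$, form a finite dimensional Lie
algebra. Their three-point motion is controllable and their four-point motion
is not. So four cannot be replaced by three in Corollary~\ref{four}.

\subsection{Antipodal fields.}
The vector fields on $S^n$ that commute with the antipodal map form a proper,
primitive, invariant algebra that has all jets at every point. It is the lift
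of $\X(\R P^n)$. Thus the covering in Theorem~\ref{main}~(ii) and condition (a)
in Corollary~\ref{criterion} are both needed.

\subsection{Hopf manifolds.}
Let $M=(\R^n\setminus\{0\})/(x\sim2x)$, with $n\ge3$. The standard coordinates
define a structure of type (S) and, for even $n$, one of type (H). For either
structure, the $m$-point motion of $\s$ is controllable for every $m$. Yet $\s$
preserves no smooth volume, because its lift would be a constant multiple of
Lebesgue measure, which does not descend to $M$. Thus the constant factors in
(S) and (H) cannot be omitted. This example also shows that controllability of
all finite sets of points does not imply density in $\Diff_0(M)$, even in the
absence of an invariant volume or contact structure.

\subsection{Holomorphic flows.}
The flows of the complete holomorphic vector fields on $\mathbb C^2$ include
all polynomial shears, so they act $m$-transitively for every $m$. All limits
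of their compositions are holomorphic. The closure of the group therefore
contains no compactly supported diffeomorphism other than the identity. Thus
compactness cannot be dropped from Corollary~\ref{alternative}.

\end{document}
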